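\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Maj}{\mathrm{Maj}}

\title{Exact Nearest Neighbors in Limited Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact nearest neighbor search among $n$ points of the Hamming cube of dimension $d=c\log n$. For every constant $\eta>0$, we give a data structure with space $n^{1+\eta}$ and query time $n^{1-\Omega(1/c^{1/3+\eta})}$, up to factors polynomial in $d$. The best previous saving in the exponent, about $1/\sqrt c$, is due to Alman, Chan and Williams and requires a polynomially large batch of queries. For single queries, savings of about $1/c$ were known for the special case of partial match. Our data structure combines polynomials over two different moduli without converting them to a common ring. We also consider the random instances of $(1+\epsilon)$-approximate search on which hashing with polynomial space requires query time $n^{1-O(\epsilon)}$. We solve them in space $n^{1+\eta}$ and query time $n^{1-\Omega(\epsilon^\eta)}$.
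\end{abstract}

\section{Introduction}

In nearest neighbor search, one preprocesses a set $X$ of $n$ points so that the point closest to a later query $y$ can be found quickly. There are two obvious solutions. One can tabulate all answers, using space exponential in the dimension, or scan $X$ on every query. A basic question is how much faster than a scan one can be when the space is close to linear.

Indyk and Wagner~\cite{IW18} nearly settled the space needed for $(1+\epsilon)$-approximate answers. They showed that $O(\epsilon^{-2}\log n\log(1/\epsilon))$ bits per point suffice for polynomially bounded coordinates. Their query procedure, however, can be slower than a scan. Table~\ref{tbl} lists the best bounds we know in the literature on the \emph{saving} $\beta$, where the time per query is $n^{1-\beta}$.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
 & Saving $\beta$ & Comments\\
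\hline
\cite{ALRW17} & $\Theta(\epsilon)$ & $(1+\epsilon)$-approximate, single query\\
\cite{Cha17} & $1/O(c\log c)$ & Partial match and range searching, single query\\
\cite{AW15} & $1/O(c\log^2c)$ & Exact, batch of $n$ queries\\
\cite{ACW16} & $1/O(\sqrt c\log^{3/2}c)$ & Exact, batch of $n$ queries\\
\hline
This paper & $\Omega(1/c^{1/3+\eta})$ & Exact, single query\\
\hline
\end{tabular}
\caption{Search in dimension $d=c\log n$. The single-query results use space $n^{1+\eta}$, for an arbitrarily small constant $\eta>0$.}
\label{tbl}
\end{table}

Each of these approaches has a limitation. Hashing needs a gap between near and far points, and its tradeoff is optimal in the list-of-points model~\cite{ALRW17}. Function inversion improves its saving by a constant factor at near-linear space~\cite{McC24}. The polynomial method of~\cite{AW15,ACW16} gives exact answers, but it evaluates its polynomials by fast matrix multiplication, so it needs many queries at once. Even in that setting, the best known polynomials give a saving of only about $1/\sqrt c$.

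\paragraph{Our results}
We pass the $1/\sqrt c$ bound, and we do so for single queries. Here $O^*$ hides factors polynomial in $d$ and $\log n$. The problems are defined in Section~\ref{sec:formal}.

\begin{theorem}\label{thm:exact}
For every $\eta>0$ there is $\kappa>0$ such that, for all $n$ and all $d=c\log n$ with $c\ge1$, the exact nearest neighbor problem has a data structure with space and preprocessing time $O^*(n^{1+\eta})$ and query time
\[ O^*\Big(n^{1-\kappa/c^{1/3+\eta}}\Big). \]
\end{theorem}

The proof is in Section~\ref{sec:exact}. The parameter $c$ may grow with $n$. The theorem beats a scan by a superpolylogarithmic factor up to dimension $\log^{4-\delta}n$, for any fixed $\delta>0$, whereas the batch algorithm of~\cite{ACW16} stops at $\log^3 n$. Running $n$ queries gives a faster batch algorithm as well. Under the Strong Exponential Time Hypothesis, the saving must tend to $0$ as $c$ grows~\cite{AW15}.

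Standard reductions, which increase $d$ by a constant factor, give the same bound for partial match, Boolean maximum inner product, and exact Euclidean search with integer coordinates of constant size. The sketch of~\cite{KOR00} reduces $(1+\epsilon)$-approximate search at a fixed radius to the case $c=O(\epsilon^{-2})$. So for small $\epsilon$, our exact data structure is faster than hashing even on the approximate problem.

On the distribution used for the hashing lower bound, the improvement is much larger. There, $X$ is uniformly random in dimension $\omega(\log n)$, and the query has correlation $\Theta(\epsilon)$ with one data point. We only need most data points to be weakly correlated with the query.

\begin{theorem}\label{thm:corr}
For every $\eta>0$ there is $\kappa>0$ such that, for every fixed $\epsilon\in(0,1)$, the correlated neighbor problem has a data structure with space and preprocessing time $O^*(n^{1+\eta})$ and expected query time $O^*(n^{1-\kappa\epsilon^\eta})$.
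\end{theorem}

The proof is in Section~\ref{sec:corr}. Both theorems are asymptotic, with very large constants, and neither attains the bit complexity of~\cite{IW18}. We do not know whether the exponent $1/3$ can be lowered.

\paragraph{Our techniques}
The first ingredient evaluates many low-degree polynomials at one query point. We place the polynomials at the positions of a \emph{tile}, which is covered by overlapping \emph{boxes}. Each box has a table, addressed by a short key that depends only on the query. The value at a position is the sum of one entry from each box containing it. There are only slightly more boxes than positions, so each polynomial costs few lookups, although it has many coefficients.

The tile is built from a small gadget. We write multiplication by a query bit as the difference of two operators. One needs only a short key, and the other has outputs that are shared by many positions. Taking the majority of several copies amplifies the sharing. This step uses the fact that the query is Boolean. The gadget is inspired by coded caching~\cite{MN14} and by the use of derivatives in private information retrieval~\cite{WY07}.

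Fast evaluation alone would not pass $1/\sqrt c$. The second ingredient computes the parity of $\sum_xG(x,y)F(x,y)$, where $G$ has low degree modulo $2$ and $F$ has low degree modulo a large power of an odd prime. Converting the product to one ring, as in~\cite{BT94}, would multiply the costs of the two tests. Instead, we decompose $G$ into boxes. What remains is to count the ones of $F$ on sets that were fixed during preprocessing, and those counts involve only the odd modulus. We treat small and large boxes differently, in the spirit of the thin matrix product algorithm of Alman and Vassilevska Williams~\cite{AV26}. Their data structure needs a list of all possible queries, and its size is nearly proportional to the length of that list. Here there are $n^c$ possible queries.

Finally, we express exact distance by such products. As in~\cite{BBR94}, two coprime moduli test equality over a range as long as their product. A sum of tests over all primes of size about $P$ extends this range by another factor of nearly $P$. We apply these tests to a sequence of growing samples of the coordinates, following~\cite{AW15}.

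\section{Formal Problem Statements}\label{sec:formal}

We use the word RAM with words of $\Theta(\log(nd))$ bits. Preprocessing is randomized and its time is measured in expectation. The query is fixed independently of the random choices. Logarithms are in base $2$, and $[m]=\{1,\ldots,m\}$.

\paragraph{Problem 1 -- Exact nearest neighbor:}
Preprocess a set $X\subset\bits^d$ of $n$ points. Given $y\in\bits^d$, report a point of $X$ at minimum Hamming distance from $y$, with probability at least $1-1/n$.

\paragraph{Problem 2 -- Correlated neighbor:}
Preprocess a set $X\subset\{-1,1\}^d$ of $n$ points. A query $y\in\{-1,1\}^d$ comes with two promises: some $x^*\in X$ has $\langle x^*,y\rangle\ge\epsilon d$, and all but at most $\sqrt n$ points $x\in X$ have $|\langle x,y\rangle|\le\epsilon d/2$. Report a point with inner product at least $\epsilon d$, with probability at least $0.9$.

\section{Basic Data Structure}\label{sec:basic}

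This section develops the tables that underlie both theorems. Its lemmas are proved in Appendix~\ref{sec:proofs}.

Fix a constant $\gamma\in(0,1/4]$. Let $B$ be at least a sufficiently large constant $B_0(\gamma)$, and let $\Delta,d$ be integers with $1\le\Delta\le d\le B\Delta$. Define
\[ \Lambda=2^{B^\gamma\Delta},\qquad \Xi=2^{\Delta/\sqrt B}. \]
These will be the overheads in space and in time, respectively.

A function $f:\bits^d\to\Z$ has \emph{degree at most $\Delta$ modulo $R$} if it is everywhere congruent to an integer polynomial of degree at most $\Delta$. The polynomial may be taken multilinear. M\"obius inversion recovers its coefficients from at most $(2eB)^\Delta\le\Lambda$ evaluations of $f$, at points of weight at most $\Delta$. In this section and the next, $O^*$ also hides factors polynomial in $B$ and $\log R$.

\subsection{The Gadget}

Set
\[ p=\lceil8/\gamma\rceil,\quad s=\lceil B^{2/p}\rceil,\quad k=\lceil\log B\rceil,\quad a=2^{16},\quad t=s4^{k-1},\quad g=a^k. \]
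Since $s\le B\le 2^k$, we have
\begin{equation}\label{eq:g}
Bt\le16^k=g^{1/4},\qquad g\le(2B)^{16}.
\end{equation}

\paragraph{Positions}
Let $\Omega_0=\bits^{a\times s}\times[a]$. For $\omega=(Z,i)\in\Omega_0$ and $j\in[s]$, let $\pi_j(\omega)$ be the matrix $Z$ with its $(i,j)$ entry flipped. Every fiber of $\pi_j$ has exactly $a$ elements, one for each $i\in[a]$. The set of positions of the gadget is $\Omega=\Omega_0^{2k-1}$.

\paragraph{Cells}
For every $j\in[s]$ and every $I\subseteq[2k-1]$ with $|I|\ge k$, define a partition of $\Omega$. Two positions $o,o'$ lie in the same class if $\pi_j(o_l)=\pi_j(o'_l)$ for the $k$ smallest $l\in I$, and $o_l=o'_l$ for all other $l\in[2k-1]$. This gives $t$ partitions, each with classes of size $g$.

A \emph{cell} is either a singleton $\{o\}$ or a class. Classes of different partitions count as different cells, even when they are equal as sets. Each position lies in $t+1$ cells, and there are $(1+t/g)|\Omega|$ cells in total.

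\paragraph{Keys}
Each cell $C$ assigns a key $h_C(v)$ to a vector $v\in\bits^s$. If $C=\{o\}$ with $o_l=(Z_l,i_l)$, the key is
\[ h_C(v)=(Z_lv)_{l\in[2k-1]}. \]
If $C$ is the class of $o$ in the partition $(j,I)$, the key is
\[ h_C(v)=\big(v_j,\ (\pi_j(o_l)v)_{l\in I}\big), \]
which does not depend on the choice of $o\in C$. All products are over the integers. Every key fits in $\lambda=2ka\lceil\log(s+1)\rceil=O(\log^2B)$ bits.

\begin{lemma}\label{lem:gadget}
Let $A$ be an abelian group and let $f_1,\ldots,f_s:\Omega\to A$. There are tables $T_C:\bits^\lambda\to A$ such that, for all $o\in\Omega$ and $v\in\bits^s$,
\[ \sum_{j=1}^sv_jf_j(o)=\sum_{C\ni o}T_C(h_C(v)). \]
The table entries are explicit integer linear combinations of the values of the $f_j$.
\end{lemma}

\subsection{Tiles}

To apply the gadget to polynomials, we arrange that each monomial takes at most one variable from each of several short lists.

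\begin{lemma}\label{lem:lists}
There are $4\Delta$ lists, each containing at most $B^2$ elements of $[d]$, such that any set of at most $\Delta$ elements of $[d]$ can be matched to distinct lists containing them. The lists can be found in expected time $O^*(\Lambda)$.
\end{lemma}

A \emph{tile} has position set $W=\Omega^N$, where $N$ is given by the next lemma. A \emph{box} is a product $\mathbf C=C_1\times\cdots\times C_N$ of cells. Its \emph{order} is the number of factors that are classes. Thus
\begin{equation}\label{eq:boxes}
\text{there are }\binom Ni\Big(\frac tg\Big)^i|W|\text{ boxes of order $i$, and each has $g^i$ positions.}
\end{equation}

\begin{lemma}\label{lem:tile}
There are an integer $N\le B^{\gamma/2}\Delta$ and key functions $h_{\mathbf C}$ on $\bits^d$, one for each box, with the following property. For every modulus $R$ and every family $(f_w)_{w\in W}$ of polynomials of degree at most $\Delta$, there are tables $T_{\mathbf C}$ with entries in $\Z_R$ such that
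\[ f_w(y)\equiv\sum_{\mathbf C\ni w}T_{\mathbf C}(h_{\mathbf C}(y))\pmod R\qquad\text{for all }w\in W,\ y\in\bits^d. \]
The tables have at most $\Lambda$ entries in total and can be built in time $O^*(\Lambda)$. All keys of a given $y$ can be computed in time $O^*(\Lambda)$.
\end{lemma}

The key functions do not depend on the polynomials, so they are the same in all tiles. For large $B$ we also have
\begin{equation}\label{eq:xi}
(1+t/g)^N\le(1+1/B)^N\le e^{N/B}\le\Xi .
\end{equation}

\subsection{Simultaneous Evaluation}

\begin{lemma}\label{lem:eval}
Any $n'\ge1$ polynomials of degree at most $\Delta$ can be preprocessed in time and space $O^*(n'\Lambda)$, so that all their values modulo $R$ at a query $y\in\bits^d$ can be computed in time $O^*(\Xi n'+\Lambda)$.
\end{lemma}

\section{Counting with Two Moduli}\label{sec:two}

We keep the parameters of Section~\ref{sec:basic}. The following theorem is the main tool for exact search.

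\begin{theorem}\label{thm:two}
Let $|X|=n$, and let $G,F:X\times\bits^d\to\bits$ be computable in time $O^*(1)$. Suppose that for every $x$, the function $G(x,\cdot)$ has degree at most $\Delta$ modulo $2$, and $F(x,\cdot)$ has degree at most $\Delta$ modulo $R\ge2$. Then after preprocessing in time and space $O^*(n\Lambda^3)$, the value
\[ \sum_{x\in X}G(x,y)F(x,y)\bmod2 \]
can be computed for any $y$ in time $O^*(\Xi^2n/R^{3/4}+\Lambda^3)$.
\end{theorem}

Let $\sigma\ge0$ be the largest integer with $g^\sigma<R$, and put $m=g^\sigma$. Call a box \emph{heavy} if its order is at least $\sigma$, and \emph{light} otherwise.

For $Y\subseteq X$ write $F(Y,y)=\sum_{x\in Y}F(x,y)$. This function has degree at most $\Delta$ modulo $R$. If $|Y|\le m$, its value lies in $[0,R)$, so its residue determines it as an integer.

Place the points of $X$ at the positions of $\lceil n/|W|\rceil$ tiles, and set $G=F=0$ at unused positions. Apply Lemma~\ref{lem:tile} to $G$, modulo $2$, in each tile $b$. Let $T^b_{\mathbf C}$ be the resulting tables, and let $X^b_{\mathbf C}$ be the set of points in box $\mathbf C$ of tile $b$. Exchanging the order of summation gives
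\begin{equation}\label{eq:swap}
\sum_{x\in X}G(x,y)F(x,y)\equiv\sum_{\mathbf C}\sum_bT^b_{\mathbf C}(h_{\mathbf C}(y))\,F(X^b_{\mathbf C},y)\pmod2.
\end{equation}

\paragraph{Preprocessing.}
Store the following.
\begin{itemize}
\item All tables $T^b_{\mathbf C}$.
\item One instance of Lemma~\ref{lem:eval}, modulo $R$, for the functions $F(X^b_{\mathbf C},\cdot)$, over all tiles $b$ and all boxes $\mathbf C$ of order exactly $\sigma$.
\item One further instance for every light box $\mathbf C$ and every possible key $z$. Let $Y_{\mathbf C,z}$ be the union of the sets $X^b_{\mathbf C}$ over the tiles with $T^b_{\mathbf C}(z)=1$. Split it into $\lceil|Y_{\mathbf C,z}|/m\rceil$ groups of size at most $m$. The instance holds the functions $F(Y,\cdot)$ of these groups $Y$.
\end{itemize}

\paragraph{Query algorithm.}
\begin{enumerate}
\item Compute all keys $h_{\mathbf C}(y)$.
\item Evaluate the integers $F(X^b_{\mathbf C},y)$ for all boxes of order $\sigma$. Obtain them for the other heavy boxes in increasing order, since a box of order $i+1$ is a disjoint union of $g$ boxes of order $i$. Add up the terms of~\eqref{eq:swap} with $\mathbf C$ heavy.
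\item For each light $\mathbf C$, put $z=h_{\mathbf C}(y)$ and compute $F(Y_{\mathbf C,z},y)$ by adding the values of its groups.
\item Return the parity of the total from Steps 2 and 3.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For a light box, the number computed in Step 3 is the inner sum of~\eqref{eq:swap}. Hence the answer is correct.

There are at most $\Lambda$ pairs $(\mathbf C,z)$, and each instance for such a pair holds at most $n$ polynomials. The instance for the heavy boxes holds at most $n\Lambda$ polynomials, each a sum over at most $|W|\le\Lambda$ points. So preprocessing takes time and space $O^*(n\Lambda^3)$.

By~\eqref{eq:g}, \eqref{eq:boxes} and~\eqref{eq:xi}, the \emph{number} of heavy boxes in a tile is
\[ |W|\sum_{i\ge\sigma}\binom Ni\Big(\frac tg\Big)^i\le|W|\Big(\frac{Bt}g\Big)^\sigma\sum_i\binom NiB^{-i}\le\Xi\,|W|\,m^{-3/4}. \]
Similarly, the \emph{total size} of the light boxes in a tile is
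\[ |W|\sum_{i<\sigma}\binom Nit^i\le|W|(Bt)^\sigma\sum_i\binom NiB^{-i}\le\Xi\,|W|\,m^{1/4}. \]
The tiles have at most $n+\Lambda$ positions altogether. Step 2 therefore handles at most $\Xi(n+\Lambda)m^{-3/4}$ boxes. Step 3 queries at most $\Lambda$ instances, with at most $\Xi(n+\Lambda)m^{-3/4}+\Lambda$ groups in total. By Lemma~\ref{lem:eval} and $\Xi\le\Lambda$, the query time is $O^*(\Xi^2nm^{-3/4}+\Lambda^3)$. Finally, $m\ge R/g$ and $g=B^{O(1)}$.
\end{proof}

\section{Exact Nearest Neighbor Search}\label{sec:exact}

We now prove Theorem~\ref{thm:exact}. Let $L=\log n$ and assume $\eta\le1$. By padding with zero coordinates, we may assume that $c$ exceeds a large constant depending on $\eta$; this affects only $\kappa$. We may also assume $L\ge c^{1/3+\eta}$, since otherwise a scan meets the bound.

Set
\[ \gamma=\eta/8,\qquad B=c^2,\qquad\Delta=\lfloor L/c^{3\gamma}\rfloor. \]
Then $1\le\Delta\le d\le B\Delta$, as Section~\ref{sec:basic} requires. Moreover $\Lambda\le n^{c^{-\gamma}}\le n^{\eta/4}$ and $\Xi=2^{\Delta/c}$.

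Let $J\ge2$ be a constant with $2^{1-J}\le\gamma$. Let $M$ be the largest power of $2$ that is at most $\Delta/J$, so that $M\ge L/(4Jc^{3\gamma})$. Put
\[ P=\lceil c^{1/3+4\gamma}\rceil,\qquad r=\lfloor\Delta/(2JP)\rfloor, \]
and let $\mathcal Q$ be the set of primes in $(P,2P]$. For large $c$,
\begin{equation}\label{eq:r}
\frac r2\ \ge\ \frac{\Delta}{8JP}\ \ge\ \frac L{32Jc^{1/3+7\gamma}}\ \ge\ \frac L{c^{1/3+\eta}}\ \ge\ 1 .
\end{equation}

\subsection{Sampled Distances}

For $1\le j<J$, sample
\[ d_j=\big\lceil L\,c^{(2-2^{1-j})/3}\big\rceil \]
coordinates uniformly with replacement. Let $S_j(x,y)$ count the sampled coordinates where $x$ and $y$ differ. Let $d_J=d$, and let $S_J(x,y)$ be the Hamming distance. Note that $d_1\le\cdots\le d_J$. Write $S=(S_1,\ldots,S_J)$.

Call $\tau\in\Z^J$ \emph{balanced} if, for all $j$,
\[ 0\le\tau_j\le d_j\qquad\text{and}\qquad|\tau_j/d_j-\tau_J/d|\le\sqrt{2L/d_j}. \]
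For a fixed $y$, Hoeffding's inequality shows that $S(x,y)$ is balanced for all $x\in X$, except with probability $2Jne^{-4L}\le2Jn^{-4}$.

\begin{lemma}\label{lem:window}
Let $\tau,\tau'$ be balanced, and suppose they agree in all coordinates before $j$. Then $|\tau_j-\tau'_j|<MP$ if $j<J$, and $|\tau_j-\tau'_j|\le6Lc^{2/3+\gamma}$ if $j=J$.
\end{lemma}
\begin{proof}
For $j=1$ the difference is at most $d_1\le2Lc^{1/3}$. For $j\ge2$, both $\tau_j/d_j$ and $\tau'_j/d_j$ are within $2\sqrt{2L/d_{j-1}}$ of $\tau_{j-1}/d_{j-1}$. Therefore
\[ |\tau_j-\tau'_j|\le6d_j\sqrt{L/d_{j-1}}\le6d_j\,c^{(-1+2^{1-j})/3}. \]
For $j<J$ this is at most $12Lc^{1/3}$, while $MP\ge Lc^{1/3+\gamma}/(4J)$ is larger. For $j=J$ it is at most $6Lc^{2/3+\gamma}$.
\end{proof}

\subsection{Modular Tests}

The last coordinate has a longer range than the others. We handle it with a sum over primes. Let
\[ U=\lfloor6Lc^{2/3+\gamma}/M\rfloor\le24Jc^{2/3+4\gamma}. \]

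\begin{lemma}\label{lem:primes}
There are functions $\phi_q:\Z\to\bits$ for $q\in\mathcal Q$, with $\phi_q$ of period $q$, such that
\[ \sum_{q\in\mathcal Q}\phi_q(uM)\equiv\mathbf1[u=0]\pmod2\qquad\text{for all integers }|u|\le U. \]
\end{lemma}
\begin{proof}
We claim that the functions with a period in $\mathcal Q$, restricted to $\{-U,\ldots,U\}$, span all $\mathbb F_2$-valued functions on that set. Otherwise, some nonzero vector $(\alpha_u)$ is orthogonal to all of them. The polynomial $\sum_u\alpha_uz^{u+U}$ is then divisible by $z^q-1$ for every $q\in\mathcal Q$.

For distinct primes, $\gcd(z^q-1,z^{q'}-1)=z-1$, so the polynomials $(z^q-1)/(z-1)$ are pairwise coprime. It follows that $2U\ge\sum_{q\in\mathcal Q}(q-1)$. By the prime number theorem this sum is $\Omega(P^2/\log P)$. Since $P^2\ge c^{2/3+8\gamma}$, we get a contradiction for large $c$.

Gaussian elimination now gives functions $\psi_q$ of period $q$ that sum to $\mathbf1[u=0]$ on this set. As $q$ is odd, we can define $\phi_q(z)=\psi_q(M^{-1}z\bmod q)$.
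\end{proof}

For a balanced $\tau$ and $q\in\mathcal Q$, define
\begin{align*}
G_\tau(x,y)&=\prod_{j\le J}\mathbf1[S_j\equiv\tau_j\bmod M],\\
F_{\tau,q}(x,y)&=\phi_q(S_J-\tau_J)\prod_{j<J}\mathbf1[S_j\equiv\tau_j\bmod q].
\end{align*}

\begin{lemma}\label{lem:identity}
If $S(x,y)$ and $\tau$ are balanced, then
\[ \mathbf1[S(x,y)=\tau]\equiv\sum_{q\in\mathcal Q}G_\tau(x,y)F_{\tau,q}(x,y)\pmod2. \]
\end{lemma}
\begin{proof}
Suppose $S$ and $\tau$ first differ at some $j<J$. By Lemma~\ref{lem:window}, $0<|S_j-\tau_j|<Mq$ for every $q\in\mathcal Q$. So $M$ and $q$ cannot both divide this difference, and every term vanishes.

Otherwise the right side equals $\mathbf1[M\mid S_J-\tau_J]\sum_q\phi_q(S_J-\tau_J)$. If $S_J-\tau_J=uM$, then $|u|\le U$ by Lemma~\ref{lem:window}, and Lemma~\ref{lem:primes} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:degree}
For every $x$, the function $G_\tau(x,\cdot)$ has degree at most $\Delta$ modulo $2$, and $F_{\tau,q}(x,\cdot)$ has degree at most $\Delta$ modulo $q^r$.
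\end{lemma}
\begin{proof}
We use a standard fact about periodic functions. Let $\phi:\Z\to\Z$ have period $D$, a power of a prime $\ell$. Let $E$ be the shift operator and $\nabla=E-1$. Since $\nabla^D\equiv E^D-1\pmod\ell$, the function $\nabla^D\phi$ is $\ell$ times an integer function of period $D$. Iterating, $\nabla^{\nu D}\phi\equiv0\pmod{\ell^\nu}$. Newton's formula then gives
\[ \phi(S_j)\equiv\sum_{i<\nu D}\nabla^i\phi(0)\binom{S_j}i\pmod{\ell^\nu}. \]
For fixed $x$, the number $S_j$ is a sum of literals of $y$, and $\binom{S_j}i$ is their $i$th elementary symmetric polynomial. So $\phi(S_j)$ has degree less than $\nu D$ modulo $\ell^\nu$.

Each of our two functions is a product of $J$ such factors. Their degrees are thus at most $JM\le\Delta$ and $Jqr\le\Delta$, respectively.
\end{proof}

\subsection{The Data Structure}

\paragraph{Preprocessing.}
Build a balanced binary tree whose leaves are the points of $X$. At each node, draw $\lceil5L\rceil$ independent uniformly random subsets of the points below it. For each nonempty subset, each balanced $\tau$ and each $q\in\mathcal Q$, build the structure of Theorem~\ref{thm:two} for $G_\tau$ and $F_{\tau,q}$, with $R=q^r$.

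\paragraph{Query algorithm.}
To \emph{test} $\tau$ at a node, compute $\sum_q\sum_xG_\tau(x,y)F_{\tau,q}(x,y)\bmod2$ on each of its random subsets. The test passes if at least one result is odd.
\begin{enumerate}
\item Test every balanced $\tau$ at the root. Among those that pass, choose one with the smallest $\tau_J$.
\item Walk down the tree, always moving to a child at which this $\tau$ passes. Return the leaf reached.
\end{enumerate}
If either step has no valid choice, return an arbitrary point.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Suppose $S(x,y)$ is balanced for all $x\in X$. By Lemma~\ref{lem:identity}, each computed bit is the parity of the number of points in the subset with $S(x,y)=\tau$. If no such point lies below the node, the test fails. If one does, the test passes except with probability $n^{-5}$. There are fewer than $2n$ nodes, and at most $n$ vectors $\tau$ occur. So all tests are correct except with total probability $2Jn^{-4}+2n^{-3}\le1/n$. In that case the chosen $\tau_J$ is the minimum distance, and the returned point attains it.

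There are at most $(d+1)^J$ balanced vectors and at most $P$ primes, and the random subsets have total size $O(nL^2)$. Preprocessing therefore takes time and space $O^*(n\Lambda^3)\le O^*(n^{1+\eta})$.

A query makes $O^*(1)$ calls to Theorem~\ref{thm:two}. For large $c$ we have $32JP\le c$, and so $2\Delta/c\le r/4$. Using~\eqref{eq:r},
\[ \Xi^2/R^{3/4}\le2^{2\Delta/c-3r/4}\le2^{-r/2}\le n^{-1/c^{1/3+\eta}}. \]
The additive term $\Lambda^3\le n^{3/4}$ is also within the claimed bound.
\end{proof}

\section{Correlated Neighbor Search}\label{sec:corr}

We amplify correlations by raising them to a power, as in the batch algorithms of Valiant~\cite{Val15} and Karppa, Kaski and Kohonen~\cite{KKK18}. Lemma~\ref{lem:eval} takes the place of their matrix multiplication.

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Assume $\eta\le1/2$. Set $\gamma=\eta/2$ and $B=\lceil\max\{B_0(\gamma),(40/\epsilon)^2\}\rceil$. Let $\Delta$ be the largest multiple of $4$ that is at most $\eta\log n/B^\gamma$. For large $n$ we have $\Delta\ge4$ and $\Delta=\Omega(\epsilon^\eta\log n)$, with an implied constant depending only on $\eta$. Also $\Lambda\le n^\eta$.

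Sample $d'=B\Delta$ coordinates with replacement, and let $Z_x$ be the average of $x_iy_i$ over the sample. Integrating Hoeffding's tail bound gives
\[ \|Z_x-\mathbb EZ_x\|_\Delta\le2\sqrt{\Delta/d'}\le\epsilon/20. \]
Split $X$ into $\lceil n/m\rceil$ groups of size at most $m=2^{\Delta/4}$. For a group $Y$, the quantity $\sum_{x\in Y}(d'Z_x)^\Delta$ is an integer polynomial of degree at most $\Delta$ in the $d'$ sampled query bits. Its value lies in $[0,m(d')^\Delta]$. Store these polynomials by Lemma~\ref{lem:eval}, with $R=m(d')^\Delta+1$. On a query, evaluate them all, and scan every group with $\sum_{x\in Y}Z_x^\Delta\ge(0.8\epsilon)^\Delta$.

By Markov's inequality, $Z_{x^*}\ge0.8\epsilon$ except with probability $4^{-\Delta}<0.1$. Since $\Delta$ is even, the group of $x^*$ is then scanned.

A point with $|\langle x,y\rangle|\le\epsilon d/2$ has $\|Z_x\|_\Delta\le0.55\epsilon$. So a group consisting of such points is scanned with probability at most
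\[ m(0.55/0.8)^\Delta\le m2^{-\Delta/2}=1/m. \]
There are at most $\sqrt n$ other groups. The expected query time is therefore $O^*(\Xi n/m+\Lambda+m\sqrt n)$. As $\Xi\le2^{\Delta/40}$ and $m\le n^{1/8}$, this is $O^*(n^{1-\kappa\epsilon^\eta})$.
\end{proof}

\appendix
\section{Deferred Proofs from Section~\ref{sec:basic}}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Fix $v$ and $j$. For $\omega=(Z,i)\in\Omega_0$, let $\chi_j(\omega)=2Z_{ij}-1$. Define two operators on functions $f:\Omega_0\to A$:
\begin{align*}
(\mathsf K_jf)(\omega)&=\sum_{\omega'}\chi_j(\omega')\,(Zv)_{i'}\,f(\omega'),\\
(\mathsf E_jf)(\omega)&=\sum_{\omega'}\chi_j(\omega')\,(\pi_j(\omega)v)_{i'}\,f(\omega').
\end{align*}
Both sums range over the $\omega'=(Z',i')$ with $\pi_j(\omega')=\pi_j(\omega)$. The vector $Zv-\pi_j(\omega)v$ equals $\chi_j(\omega)v_j$ in coordinate $i$ and is zero elsewhere. The only $\omega'$ in the sums with $i'=i$ is $\omega$ itself. Hence
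\begin{equation}\label{eq:op}
\mathsf K_j=v_j\,\mathrm{Id}+\mathsf E_j.
\end{equation}

Let $\Maj$ be the multilinear integer polynomial that computes the majority of $2k-1$ bits. For $u\in\bits$ we claim that
\begin{equation}\label{eq:maj}
\Maj(u+\xi_1,\ldots,u+\xi_{2k-1})=u+\sum_{|I|\ge k}\alpha_I(u)\prod_{l\in I}\xi_l
\end{equation}
for some integers $\alpha_I(u)$. Indeed, suppose $|I|<k$ and set $\xi_l=0$ for all $l\notin I$. At least $k$ arguments are then equal to $u$. The remaining multilinear polynomial equals $u$ on all Boolean arguments, and hence identically. This proves~\eqref{eq:maj}.

For functions on $\Omega$, let $\mathsf K_j^{(l)}$ and $\mathsf E_j^{(l)}$ denote the two operators acting on coordinate $l$. Operators on different coordinates commute. Substituting~\eqref{eq:op} into~\eqref{eq:maj} and summing over $j$ gives
\[ \sum_jv_jf_j=\sum_j\Maj\big(\mathsf K_j^{(1)},\ldots,\mathsf K_j^{(2k-1)}\big)f_j-\sum_j\sum_{|I|\ge k}\alpha_I(v_j)\Big(\prod_{l\in I}\mathsf E_j^{(l)}\Big)f_j. \]
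Evaluate this at a position $o$, with $o_l=(Z_l,i_l)$. Each product of operators is a tensor product, so its row at $o$ is the tensor product of the rows at the $o_l$.

The first sum therefore depends on $v$ only through the vectors $Z_lv$. These form the key of $\{o\}$, and we take this sum as $T_{\{o\}}$.

The term indexed by $(j,I)$ depends on each $o_l$ with $l\in I$ only through $\pi_j(o_l)$. So it is constant on each class $C$ of the partition $(j,I)$. It depends on $v$ only through $h_C(v)$, and we take it, with its sign, as $T_C$. Entries at keys that never occur are set to zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Let $\nu=\lceil\log(d/\Delta)\rceil+6$. Each element of $[d]$ joins $\nu$ lists, chosen independently and uniformly from $2\Delta$ lists. By Hall's theorem, if a required matching is missing, then for some $i\le\Delta$ there are $i$ elements whose choices all lie in $i$ lists. This has probability at most
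\[ \sum_{i=1}^\Delta\binom di\binom{2\Delta}i\Big(\frac i{2\Delta}\Big)^{\nu i}\le\sum_{i\ge1}\Big(\frac{e^2d}{2\Delta}\,2^{2-\nu}\Big)^i\le\sum_{i\ge1}4^{-i}=\frac13. \]
We check all of the at most $(eB)^\Delta$ sets, and repeat if necessary.

The lists have total length at most $\nu d\le\nu B\Delta\le B^2\Delta$. Splitting them into pieces of length at most $B^2$ gives at most $3\Delta$ lists and preserves all matchings. Add empty lists to reach $4\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tile}]
A \emph{palette} is a collection of lists of Boolean functions of $y$, which we call its variables. A \emph{polynomial over the palette} is a formal $\Z_R$-linear combination of monomials that take at most one variable from each list.

Start with the lists of Lemma~\ref{lem:lists}, viewing $i\in[d]$ as the function $y_i$. Pad each list with zero functions to length $s^p\ge B^2$. Every $f_w$ can be written as a polynomial over this palette.

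\emph{One step.} Let $(f_o)_{o\in\Omega}$ be polynomials over a common palette. Choose a list of length $s^u$ with $u\ge1$, and split it into blocks $v^{(1)},\ldots,v^{(s^{u-1})}$ of $s$ variables each. Let $A$ be the group of polynomials over the other lists. Write
\[ f_o=f_0(o)+\sum_b\sum_{j=1}^sv^{(b)}_jf_{b,j}(o),\qquad f_0(o),\ f_{b,j}(o)\in A. \]
Apply Lemma~\ref{lem:gadget} to each block $b$. As functions of $y$, we obtain
\[ f_o=\sum_{C\ni o}f_C,\qquad\text{where}\quad f_C=\sum_bT_{C,b}\big(h_C(v^{(b)})\big), \]
with $f_0(o)$ added to $f_C$ when $C=\{o\}$.

Expand each table $T_{C,b}$ as a multilinear polynomial in the $\lambda$ bits of its key, with coefficients in $A$. Replace the chosen list by $\lambda$ new lists, where the $i$th list holds the $i$th bit of $h_C(v^{(b)})$ for every block $b$. A monomial of $f_C$ uses key bits from only one block, so it takes at most one variable from each new list. Thus $f_C$ is a polynomial over the new palette. This palette depends only on the old palette and on $C$. One list of length $s^u$ has become $\lambda$ lists of length $s^{u-1}$.

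\emph{Iteration.} Always choose the first list of length greater than $1$. After
\[ N=4\Delta(1+\lambda+\cdots+\lambda^{p-1}) \]
steps there are $H=4\Delta\lambda^p\ge N$ lists, each of length $1$.

We use coordinate $i$ of the tile for step $i$. After $i$ steps, there is a palette for each sequence of cells $(C_1,\ldots,C_i)$, and there are polynomials over these palettes such that
\[ f_w=\sum_{C_1\ni w_1,\ldots,C_i\ni w_i}f_{C_1,\ldots,C_i,w_{i+1},\ldots,w_N}. \]
To continue, fix $C_1,\ldots,C_i$ and $w_{i+2},\ldots,w_N$. The polynomials indexed by $w_{i+1}\in\Omega$ share a palette, so the step above applies to them.

At the end, the palette of a box $\mathbf C$ consists of $H$ Boolean functions of $y$. They form its key $h_{\mathbf C}(y)$. The table $T_{\mathbf C}$ lists the values of the polynomial $f_{\mathbf C}$ at all $2^H$ keys.

\emph{Size.} At each step there are at most $(2|\Omega|)^N$ polynomials, each with at most $(s^p+1)^H$ coefficients. Let $Q$ be the product of these two bounds. We have $\log|\Omega|=O(s\log B)$, $s\le2B^{\gamma/4}$ and $\lambda=O(\log^2B)$, and $p$ is a constant. So for large $B$,
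\[ N\le\log Q=O(Hs\log B)\le B^{\gamma/2}\Delta. \]
The tables have at most $Q$ entries in total. Building them, or computing all keys of a query, takes $Q^{O(1)}\le\Lambda$ operations on integers and elements of $\Z_R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:eval}]
Place the polynomials in $\lceil n'/|W|\rceil$ tiles, filling unused positions with zero, and store the tables of Lemma~\ref{lem:tile}. On a query, compute the keys and read one entry for each box of each tile.

The sums over boxes are computed by Yates's algorithm, in $N$ passes. Pass $i$ replaces the index $C_i$ by an index $w_i\in\Omega$, by adding the $t+1$ entries with $C_i\ni w_i$. No intermediate array is larger than the number of boxes. That number is at most $\Xi|W|$ by~\eqref{eq:xi}, and it is also at most $\Lambda$. The total time is therefore $O^*(\Xi n'+\Lambda)$.
\end{proof}

\end{document}
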